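\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Sobolev threshold for Schr\"odinger maps]
{The Sobolev threshold for Schr\"odinger flow into almost Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55; Secondary 58J40, 53C15}
\keywords{Schr\"odinger map, almost Hermitian manifold, trilinear estimate, norm inflation}
\begin{abstract}
We prove that the Schr\"odinger flow from a closed Riemannian manifold of dimension $m\ge3$ into a compact almost Hermitian manifold is locally well-posed in $H^s$ for every real $s>m/2+1$. The previous theorem required an even integer $s>m/2+5$. The exponent $m/2+1$ cannot be lowered: for every $m\ge2$ we give an example with norm inflation in the whole range $m/2<s<m/2+1$. For $m=2$ and $m=1$ we obtain well-posedness when $s>9/4$ and $s>2$ respectively. The main tool is a trilinear estimate for Schr\"odinger waves on an arbitrary closed manifold.
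\end{abstract}
\maketitle

\section{Introduction}
Fix a closed Riemannian manifold $(M,g)$ of dimension $m$ and a compact almost Hermitian manifold $(N,J,h)$ without boundary. We ask how much regularity of $u_0:M\to N$ is needed to solve
\begin{align}
\p_tu&=J_u\tau(u),\label{pde}\\
u(0,\cdot)&=u_0,\label{data}
\end{align}
where $\tau(u)=\operatorname{trace}\nabla du$ is the tension field. Embed $N$ isometrically in a Euclidean space so that $0\in N$. Let $\Pi(p)$ be the orthogonal projection onto $T_pN$, put $A(p)=J_p\Pi(p)$, and write $\Delta=\Delta_g$. Then \eqref{pde} is the quasilinear system
\[
\p_tu=A(u)\Delta u,\qquad A^T=-A,\qquad A^2=-\Pi .
\]

For $N=\mathbb S^2$ this is the Landau--Lifshitz equation of ferromagnetism. Nearly all of the theory concerns K\"ahler targets. One line of work rewrites \eqref{pde} in a moving frame, as Chang, Shatah and Uhlenbeck did in \cite{CSU}. It has led to global results for small data on Euclidean spaces \cite{BIKT,Li}. A second line treats large data by energy estimates. Koiso \cite{Koiso} dealt with closed curves. Ding and Wang \cite{DW} and McGahagan \cite{McG} constructed local solutions in Sobolev spaces of integer order above $m/2+1$; see also \cite{SW} for uniqueness. Recently Tu and Zhou \cite{TZ} reached $s>m/2+5/6$ when $M$ is a flat torus, $m\ge2$, and $N$ is compact K\"ahler.

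When $J$ is not parallel, the energy estimates lose a derivative, and a compact $M$ offers no local smoothing to recover it \cite{Doi}. Chihara \cite{Chihara} removed the loss by a pseudodifferential correction of order $-1$. He proved that if $k$ is an integer with $2k>m/2+5$, then every $u_0\in H^{2k}$ has a unique solution in $C([-T,T];H^{2k})$. Here $T$ depends only on the $H^{2k_0}$ norm of $u_0$, where $k_0$ is the least such $k$. We know of no later improvement for general almost Hermitian targets.

Our aim is to find the best exponent in this theorem. For real $s>m/2$ let $H^s(M;N)$ be the set of $N$-valued elements of the usual Sobolev space. Put
\[
\gamma_m=\max\Big\{\frac m2-1,\frac{m-1}4\Big\},\qquad s_m=2+\gamma_m .
\]
Thus $s_1=2$, $s_2=9/4$, and $s_m=m/2+1$ for $m\ge3$.

\begin{theorem}\label{main}
Let $s>s_m$ and $R>0$. There is $T>0$ such that for every $u_0\in H^s(M;N)$ with $\|u_0\|_{H^s}\le R$ the problem \eqref{pde}--\eqref{data} has a solution $u\in C([-T,T];H^s(M;N))$. It is unique in $L^\infty(-T,T;H^{s_0}(M;N))$ for every $s_0\in(s_m,s]$. The map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$. If moreover $u_0\in H^\sigma$ with $\sigma>s$, then $u\in C([-T,T];H^\sigma)$.
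\end{theorem}

\begin{theorem}\label{ill}
Let $M$ be the round sphere $\mathbb S^m$ if $m\ge3$, and the flat torus $(\mathbb R/2\pi\mathbb Z)^2$ if $m=2$. Let $N$ be the Iwasawa manifold with the Hermitian metric \eqref{iwasawa}, and let $m/2<s<m/2+1$. There are a point $p\in N$, times $t_n\to0$ and smooth solutions $u_n$ of \eqref{pde} on $[0,t_n]\times M$ such that
\[
\|u_n(0)-p\|_{H^s}\to0,\qquad \|u_n(t_n)-p\|_{H^s}\to\infty .
\]
\end{theorem}

Hence for $m\ge3$ the range in Theorem~\ref{main} is optimal for the class of all $M$ and $N$, apart from the endpoint $s=m/2+1$, which we do not decide. For $m=2$ the interval $2\le s\le9/4$ remains open, and for $m=1$ we claim no optimality. On the two-torus, with $11/6<s<2$, the flow is well-posed for K\"ahler targets by \cite{TZ}, and Theorem~\ref{ill} shows that this fails for Hermitian targets.

We outline the proof of Theorem~\ref{main}. We modify the energy of each dyadic piece $P_\lambda u$ by a term of order $-1$, which is a frequency-localized form of Chihara's correction. What remains has the shape $\iint\nabla^2u\cdot P_\lambda u\cdot P_\lambda u$, and the Sobolev embedding controls it only for $s>m/2+2$. However, each factor behaves like a free wave for a time equal to the reciprocal of its frequency. This is the time scale of the Strichartz estimates of Burq, G\'erard and Tzvetkov \cite{BGT1} and of Hani's bilinear estimates \cite{Hani}. Those estimates gain half a derivative. We prove a trilinear estimate that gains almost a whole derivative when $m\ge3$; see \cite{BHT} for related Euclidean estimates. Its proof combines a positive commutator argument in the manner of Mourre \cite{Mourre} with a one-directional interaction Morawetz inequality, of the kind used in \cite{PV,TZ}. We pass to rough data by means of Tao's frequency envelopes, as in \cite{IT}. Theorem~\ref{ill} comes from a resonance of three eigenfunctions. On the sphere two of them concentrate on a great circle, as in the instability result of \cite{BGT3}.

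Section~\ref{sec:tri} contains the trilinear estimate. Theorems~\ref{main} and \ref{ill} are proved in Sections~\ref{sec:energy} and \ref{sec:ill} respectively.

\section{A Trilinear Estimate}\label{sec:tri}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product of $L^2(M)$, $d$ for the distance on $M$, and $\HH=-\Delta$. In this section and the next, $\lambda,\mu,\nu\ge1$ are dyadic. For $\psi\in C_0^\infty(0,\infty)$ put $\psi_\lambda=\psi(\lambda^{-2}\HH)$; when $\lambda=1$ the support of $\psi$ may contain $0$. A function \emph{has frequency} $\lambda$ if it lies in the range of such an operator. Constants may depend on the cutoffs. Let $1=\sum P_\lambda$ be a Littlewood--Paley decomposition into real operators of this form.

We use the following standard consequences of the semiclassical calculus \cite{BGT1,BGT2,Zworski}. Here and below $k$ is arbitrarily large.
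\begin{itemize}
\item[(F1)] The derivatives of order $j$ of the kernel of $\psi_\lambda$ are $O(\lambda^{m+j}(1+\lambda d)^{-k})$. So $\psi_\lambda$ is bounded on every $L^p$, Bernstein's inequalities hold, and $\|[\psi_\lambda,c]\|_{L^2\to L^2}\lesssim\lambda^{-1}\|\nabla c\|_{L^\infty}$.
\item[(F2)] Differential operators, and multiplications by functions with $|\nabla^jc|\lesssim\lambda^{\rho j}$ for all $j$ and a fixed $\rho<1$, preserve frequency $\lambda$ up to errors $O(\lambda^{-k})$ in every Sobolev norm.
\item[(F3)] If $w_j$ has frequency $\lambda_j$ and $\lambda_1\le\lambda_2\ll\lambda_3$, then $|\int_Mw_1w_2w_3|\lesssim\lambda_3^{-k}\prod\|w_j\|$.
\end{itemize}
For functions on $[0,T]\times M$, with $T\le1$, define
\[
\|w\|_{X_\lambda}=\inf_{w=w^++w^-}\sum_\pm\Big(\|w^\pm\|_{L^\infty L^2}+\lambda^{-1}\|(i\p_t\pm\Delta)w^\pm\|_{L^\infty L^2}\Big).
\]

\begin{proposition}\label{tri}
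For every $\gamma>\gamma_m$ there is $\theta\in(0,1]$ such that, if $w_j$ has frequency $\lambda_j$ and $\lambda_1\le\lambda_2\le\lambda_3$, then
\[
\Big|\int_0^T\!\!\int_Mw_1w_2w_3\Big|\lesssim T^\theta\lambda_1^\gamma\Big(\frac{\lambda_2}{\lambda_3}\Big)^k\prod_{j=1}^3\|w_j\|_{X_{\lambda_j}} .
\]
\end{proposition}

The proof is a $TT^*$ argument. Let $\mu\le\lambda$ with $\mu$ large, and put $L=\mu^\ep$ with $\ep>0$ small. We write $X\lessapprox Y$ for $X\lesssim L^CY$, where $C$ depends only on $m$. A quantity is \emph{negligible} if it is $O(\mu^{-k})$ with $k$ as large as we please. Fix a real cutoff $\psi$. For a time interval $I$ put
\[
B_I(V,W)=\int_Ie^{-it\Delta}\psi_\mu(\bar VW)\,dt,\qquad
\|V\|_I=\sup_I\|V\|+\int_I\|(i\p_t+\Delta)V\|\,dt .
\]

\begin{lemma}\label{off}
Let $\mu^{-2}\le\sigma\lesssim(L\mu)^{-1}$ and $|I|\le\min\{\sigma,\lambda^{-1}\}$. Suppose that $|t-t'|+\mu^{-2}\approx\sigma$ on $I\times I'$. If $V,W$ have frequency $\lambda$, then
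\[
|\la B_I(V,W),B_{I'}(V',W')\ra|\lessapprox\lambda^{-1}\sigma^{-\frac{m-1}2}|I'|\,\|V\|_I\|W\|_I\|V'\|_{I'}\|W'\|_{I'} .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the kernel.} Choose $r_0>0$ so that, for every $z\in M$, the function $\varphi=d(\cdot,z)^2/4$ is smooth with $\nabla^2\varphi\ge g/4$ on a neighborhood of the closed ball $B(z,6r_0)$. Extend it smoothly from this ball to $M$, with bounds uniform in $z$. Replace $t$ by $it$ in the heat parametrix of \cite{MP}. This gives an operator $E(t)$ with kernel
\[
(4\pi it)^{-m/2}e^{i\varphi(x)/t}\sum_{j\le n}t^jb_j(x,z),
\]
where the $b_j$ are smooth and supported in $d(x,z)<r_0$. By stationary phase, $E(t)\to1$ on smooth functions as $t\to0$. The kernel of $(\p_t-i\Delta)E$ is $t^{n-m/2}e^{i\varphi/t}$ times a smooth function, plus terms supported in $d\ge r_0/2$. When the latter are composed with $\psi_\mu^2$, each integration by parts in $z$ gains a factor $\mu|t|$. Take $n$ large. Duhamel's formula and the Sobolev embedding then show that
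\[
(e^{it\Delta}-E(t))\psi_\mu^2\quad\text{has negligible kernel for }|t|\lesssim(L\mu)^{-1}.
\]
The same integration by parts and (F1) show that
\begin{equation}\label{speed}
\text{the kernel of $e^{it\Delta}\psi_\mu^2$ is negligible if $|t|\lesssim\sigma$ and $d\ge L\mu\sigma$.}
\end{equation}

Up to conjugation, the inner product in the lemma is
\[
\int_{I'}\int_I\big\la e^{i(t-t')\Delta}\psi_\mu^2(\bar V'W')(t'),(\bar VW)(t)\big\ra\,dt\,dt' .
\]
If $\sigma\gg\mu^{-2}$, then $|t-t'|\approx\sigma$. Otherwise we arrange this by replacing $t-t'$ with $t-t'+C\mu^{-2}$ and $\psi(x)^2$ with $e^{iCx}\psi(x)^2$. Insert $E$ and use the $L^1$ boundedness in (F1). After a translation in time, it remains to show that
\begin{equation}\label{sp}
\Big|\int_I\int_Me^{i\varphi/t}\,b\,V\bar W\Big|\lessapprox\frac{\sigma}{\delta},\qquad\delta=\lambda\sqrt\sigma\ge1 .
\end{equation}
Here $\|V\|_I=\|W\|_I=1$ and $|t|\approx\sigma$ on $I$. The amplitude $b(t,x)$ is supported in $B(z,r_0)$, is bounded with all its $x$-derivatives, and satisfies $|\p_tb|\lesssim\sigma^{-1}$.

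\emph{Step 2: removing the phase.} Let $r=\min\{r_0,L\lambda\sigma\}$. Let $\chi$ be a standard cutoff equal to $1$ on $B(z,r)$ and supported in $B(z,2r)$. On the support of $(1-\chi^2)b$ we have $|\nabla\varphi/t|\gtrsim L\lambda$, whereas $\|\nabla^j(V\bar W)\|_{L^1}\lesssim\lambda^j$. By integration by parts, this region contributes $|I|$ times a negligible quantity. The rest is $\int_I\la v,U\ra dt$, where
\[
v=b\chi V,\qquad U=e^{-i\varphi/t}\chi W .
\]
We also need $\tilde v=b\chi\lambda^2\HH^{-1}V$ and the self-adjoint operator
\[
\DD=i[\HH,\varphi]=-i(2\nabla\varphi\cdot\nabla+\Delta\varphi).
\]
We have $|\nabla\varphi|^2=\varphi$ on the support of $\chi$, $\lambda r\gtrsim1$, and $|I|\lambda/r\lesssim1$. Hence
\begin{equation}\label{eqs}
(i\p_t-\HH)v,\quad(i\p_t-\HH)\tilde v,\quad(i\p_t-\HH-\DD/t)U,\quad\lambda^2v-\HH\tilde v
\end{equation}
are $O(1)$ in $L^1(I;L^2)$. The functions $v,\tilde v,U$ are $O(1)$ in $L^2$ and $O(L\lambda)$ in $H^1$.

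\emph{Step 3: a positive commutator.} The second order operator $Q=i[\HH,\DD]$ satisfies
\[
\la Qw,w\ra=\int_M4\nabla^2\varphi(\nabla w,\nabla\bar w)-(\Delta^2\varphi)|w|^2\ge\|\nabla w\|^2-C\|w\|^2
\]
for $w$ supported in $B(z,6r_0)$. The group $e^{ia\DD}$ is composition with the flow of $2\nabla\varphi$, times a Jacobian factor. Near $z$ this flow is the dilation by $e^a$. So for bounded $a$ the group is bounded on $H^{\pm1}$, and its commutator with a second order differential operator is $O(|a|)$ from $H^1$ to $H^{-1}$. Therefore, in this operator norm,
\[
i[\HH,e^{ia\DD}]=ia\int_0^1e^{ia'a\DD}Qe^{i(1-a')a\DD}da'=iae^{ia\DD}Q+O(a^2).
\]
Let $\mathcal G$ be the set of real functions in $L^2(\mathbb R)$ with Fourier transform supported in $[-1,1]$. Write $\mathsf F=F(\DD/\delta)$, and similarly for other letters. If $F'=G_1G_2$ with $G_1,G_2\in\mathcal G$, Fourier inversion gives
\begin{equation}\label{comm}
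i[\HH,\mathsf F]=\delta^{-1}\mathsf G_1Q\mathsf G_2+O(\delta^{-2}),\qquad[\HH,\mathsf G_1]=O(\delta^{-1}),
\end{equation}
again from $H^1$ to $H^{-1}$.

Take $F'=G^2$ with $G\in\mathcal G$, and let $w\in\{v,\tilde v,U\}$. Then $\mathsf F$ is bounded and commutes with $\DD$, and $\mathsf Gw$ is supported in $B(z,6r_0)$. Integrate $\frac d{dt}\la\mathsf Fw,w\ra$ over $I$, using \eqref{eqs}, \eqref{comm} and $|I|\lambda^2\le\delta^2$. This yields
\begin{equation}\label{kato}
\int_I\|\mathsf Gw\|_{H^1}^2\,dt\lessapprox\delta .
\end{equation}

\emph{Step 4: conclusion.} Now put $S(x)=\frac{\sin(x/4)}{x/4}$ and $F(x)=(1-S(x)^2)/x$. Then $F'=(xF')F+(SF')S$, and all four factors belong to $\mathcal G$. By \eqref{eqs},
\[
\frac d{dt}\la\mathsf Fv,U\ra=\la i[\HH,\mathsf F]v,U\ra+\frac{i\delta}t\big(\la v,U\ra-\la\mathsf Sv,\mathsf SU\ra\big)+e(t),
\]
with $\|e\|_{L^1(I)}\lesssim1$. The first term on the right is $\lessapprox1$ in $L^1(I)$ by \eqref{comm} and \eqref{kato}. Multiplying by $t/\delta$ and integrating, we get
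\[
\Big|\int_I\big(\la v,U\ra-\la\mathsf Sv,\mathsf SU\ra\big)dt\Big|\lessapprox\frac\sigma\delta .
\]
In the second inner product replace $v$ by $\lambda^{-2}\HH\tilde v$, and commute $\HH$ with $\mathsf S$. By \eqref{eqs}--\eqref{kato},
\[
\int_I|\la\mathsf Sv,\mathsf SU\ra|\,dt\lessapprox\frac1{\lambda^2}+\frac{|I|}\delta+\frac1{\lambda^2}\int_I\|\nabla\mathsf S\tilde v\|\|\nabla\mathsf SU\|\,dt\lessapprox\frac\delta{\lambda^2}=\frac\sigma\delta .
\]
This proves \eqref{sp}.
\end{proof}

Put $\Sigma=\mu^{2\gamma_m-1}$. The definition of $\gamma_m$ gives
\begin{equation}\label{Sigma}
\sigma^{(3-m)/2}\le\Sigma\qquad(\mu^{-2}\le\sigma\le\mu^{-1}).
\end{equation}

\begin{lemma}\label{diag}
If $|I_0|\le L^{-4}\lambda^{-1}$ and $V,W$ have frequency $\lambda$, then
\[
\|B_{I_0}(V,W)\|^2\lessapprox\lambda^{-1}\Sigma\,\|V\|_{I_0}^2\|W\|_{I_0}^2 .
\]
\end{lemma}

\begin{proof}
By Duhamel's formula it suffices to treat free solutions $V,W$, on all such intervals. If $|I_0|\le\mu^{-2}$, apply Lemma~\ref{off} with $\sigma=\mu^{-2}$. So assume $|I_0|>\mu^{-2}$. Then $\mu^2>L^4\lambda$, so negligible errors can be dropped, and
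\[
\kappa:=\frac\mu{L\lambda}\ge L\lambda^{-1/2}\ge\lambda^{-(1-\ep)/2}.
\]

\emph{Step 1: localization in phase space.} Decompose the data of $V$ and $W$ by a pseudodifferential partition of unity into balls of radius $\kappa$ in the variables $(x,\xi/\lambda)$. The pieces are almost orthogonal. The symbols lie in the semiclassical class $S_\rho$ with parameter $1/\lambda$ and $\rho=(1-\ep)/2<1/2$, in which the symbolic calculus and Egorov's theorem hold \cite{Zworski}. So during $I_0$ each piece stays microlocalized, up to negligible errors, in a ball of radius $C\kappa$ around a trajectory $(x(t),\xi(t))$ of the Hamiltonian $|\xi|_g^2$.

Take a piece of $V$ and a piece of $W$, with trajectories $(x,\xi)$ and $(x',\xi')$. Their contribution to $\psi_\mu(\bar VW)$ is negligible unless, at some $t_0\in I_0$, we have $d(x,x')\lesssim\kappa$ and $|\xi'-\xi|\approx\mu$ in local coordinates. Each piece has $\lessapprox1$ such partners. By the Cauchy--Schwarz inequality it suffices to treat one such pair. We discard pieces of negligible norm, call the pair $V,W$ again, and normalize $\|V\|=\|W\|=1$.

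Let $Z$ be a differential operator of order $j$ whose principal symbol equals $c+O(\lambda^j\kappa)$ along the trajectory of $V$, with $c$ constant. On the ball where $V$ is microlocalized, $(Z-c)/(\lambda^j\kappa)$ has a symbol bounded in $S_\rho$. Hence
\begin{equation}\label{mom}
\|(Z-c)^kV\|\lesssim(\lambda^j\kappa)^k,
\end{equation}
and likewise for $W$.

Use normal coordinates centered at $x(t_0)$, with $\xi=\xi(t_0)$ on the first axis, and put $\zeta=\xi'(t_0)-\xi$. Suppose first that $\lambda\gg\mu$ and $|\zeta_1|\ge|\zeta|/2$. The energies of the two trajectories then differ by
\[
2\xi_1\zeta_1+|\zeta|^2+O(\lambda\mu/L),
\]
which has size $\lambda\mu\gg\mu^2$. By \eqref{mom} with $Z=\HH$, the spectra of $V$ and $W$ lie within $L^{-1/2}\lambda\mu$ of these energies, up to negligible errors. So the integrand of $B_{I_0}$ has time frequencies of size $\lambda\mu$. It is $O(\mu^{m/2})$ in $L^2$. Therefore $\|B_{I_0}\|^2\lesssim\mu^{m-2}\lambda^{-2}\le\Sigma/\lambda$.

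In the remaining case there is an index $j$ with $|\zeta_j|\approx\mu$ and $|\xi_j|\lesssim\mu$. Let $y$ be the $j$th coordinate, extended smoothly to $M$, and let $Y=i[\HH,y]$. The principal symbol of $Y$ along a trajectory is $\dot y$. The first trajectory is a straight line. The second stays within $O(\mu/\lambda)$ of it in the variables $(x,\xi/\lambda)$, so its acceleration is $O(\lambda\mu)$. Put $c_1=2\xi_j$ and $c_2=2(\xi_j+\zeta_j)$. Then \eqref{mom} gives, on $I_0$,
\begin{equation}\label{vel}
\|(Y-c_1)^kV\|+\|(Y-c_2)^kW\|\lesssim(\mu/L)^k,
\end{equation}
where $|c_1|+|c_2|\approx|c_1-c_2|\approx\mu$.

\emph{Step 2: an interaction inequality.} Let $\mu^{-2}\le\sigma\le|I_0|$ and $r=L\mu\sigma$, so that $r^{-1}\le\mu/L$. Put $G(a)=(1+a^2)^{-1/2}$ and $G_p=G(y/r-p)$ for $p\in\mathbb R$. We claim that, up to a negligible error,
\begin{equation}\label{wt}
\|G_p(Y-c_1)V\|\le L^{-1/2}\mu\|G_pV\|,
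\end{equation}
and likewise for $W$ and $c_2$. Let $a_n=\|G_p(Y-c_1)^nV\|$. Integration by parts gives $a_n^2\le a_{n-1}(a_{n+1}+Cr^{-1}a_n)$. If $a_1>L^{-1/2}\mu a_0$, induction gives $a_{n+1}\ge\frac12L^{-1/2}\mu a_n$ for $n\le k$ and large $\mu$. Then \eqref{vel} forces $a_1\lesssim\mu L^{-k/2}$, which proves the claim.

Define
\[
\mathcal M(t)=\iint_{M\times M}G\Big(\frac{y(x)-y(x')}r\Big)^2|V(t,x)|^2|W(t,x')|^2 ,
\]
and let $\mathcal I(t)$ be the same integral with $\arctan$ in place of $G^2$. For every real $\Phi$ we have
\begin{equation}\label{flux}
\frac d{dt}\int_M\Phi(y)|V|^2=\operatorname{Re}\la\Phi'(y)YV,V\ra .
\end{equation}
With \eqref{wt}, this gives $\mathcal I'=r^{-1}(c_1-c_2+O(L^{-1/2}\mu))\mathcal M$ up to a negligible error. Since $\mathcal I$ is bounded,
\begin{equation}\label{mor}
\int_{I_0}\mathcal M\,dt\lesssim r/\mu=L\sigma .
\end{equation}

\emph{Step 3: summation.} Take a Whitney decomposition of $I_0\times I_0$ relative to the diagonal, stopped at scale $\mu^{-2}$. It consists of squares $I\times I'$ of side $\sigma=2^{-i}|I_0|\ge\mu^{-2}$, on which $|t-t'|+\mu^{-2}\approx\sigma$. Each $I$ occurs $O(1)$ times.

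Fix one square. Choose $\chi\in C_0^\infty(\mathbb R)$ so that the functions $\chi_n=\chi(y/r-n)$ satisfy $\sum_{n\in\mathbb Z}\chi_n^2=1$. We omit negligible errors. By \eqref{wt} and \eqref{flux}, $\|G_nV\|$ changes by at most a bounded factor in time $O(\sigma)$. The identity $[\HH,\Phi(y)]=-i\Phi'(y)Y-\Phi''(y)|\nabla y|^2$ gives $\|[\HH,\chi_n]V\|\lesssim\sigma^{-1}\|G_nV\|$. Hence
\[
\|\chi_nV\|_I+\|\chi_nV\|_{I'}\lesssim\|G_nV(t)\|\qquad(t\in I),
\]
and likewise for $W$. By (F2), $\chi_nV$ and $\chi_nW$ have frequency $\lambda$.

Write $B_I(V,W)=\sum_nB_I(\chi_nV,\chi_nW)$, and similarly on $I'$. By \eqref{speed}, only indices at bounded distance interact. Lemma~\ref{off} and \eqref{Sigma} give, for every $t\in I$,
\[
|\la B_I(V,W),B_{I'}(V,W)\ra|\lessapprox\frac\Sigma\lambda\sum_n\|G_nV(t)\|^2\|G_nW(t)\|^2\lesssim\frac\Sigma\lambda\mathcal M(t).
\]
Average over $t\in I$ and sum over the squares of side $\sigma$. By \eqref{mor} the sum is $\lessapprox\Sigma/\lambda$. There are $O(\log\mu)$ values of $\sigma$, so the lemma follows.
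\end{proof}

\begin{proof}[Proof of Proposition~\ref{tri}]
By (F3) we may assume $\lambda_2\approx\lambda_3=\lambda$. Put $\mu=\lambda_1$ and normalize the three norms. Bernstein's inequality gives the bound $T\mu^{m/2}$. By taking a geometric mean and choosing $\ep$ small, it suffices to prove the bound $\lessapprox\mu^{\gamma_m}$ for large $\mu$. We may assume that each $w_j$ has a single sign in the definition of $X_{\lambda_j}$.

Suppose that $w_2,w_3$ have the same sign, and that either $w_1$ has this sign too or $\mu\ll\lambda$. Extend $e^{\mp it\Delta}w_j$ continuously by constants outside $[0,T]$, and truncate it smoothly to time frequencies at most $c\lambda^2$, with $c$ small. This changes $w_j$ by $O(\lambda^{-1})$ in $L^\infty L^2$. After the truncation, $\int_Mw_1w_2w_3$ is $O(\mu^{m/2})$ and has time frequencies of size $\lambda^2$. So the original integral is $O(\lambda^{-1}\mu^{m/2})=O(\mu^{\gamma_m})$.

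In all other cases the integrand can be written $fV\bar W$, after conjugation and, if $\mu\approx\lambda$, relabeling. Here $f,V,W$ have sign $+$, $f=\psi_\mu f$, and $V,W$ have frequency $\lambda$. Let $|I_*|\le(L\mu)^{-1}$. Split $I_*$ into $\lessapprox\lambda/\mu$ intervals of length $\ell=L^{-4}\lambda^{-1}$, the last possibly shorter. On each of them $\|V\|_I,\|W\|_I\lesssim1$. Use Lemma~\ref{diag} for equal or adjacent intervals and Lemma~\ref{off} for the other pairs. With \eqref{Sigma} we obtain
\[
\|B_{I_*}(V,W)\|^2\lessapprox\frac1\mu\Big(\Sigma+\int_0^{|I_*|}(t+\mu^{-2})^{-\frac{m-1}2}dt\Big)\lessapprox\mu^{2\gamma_m-2}.
\]
This holds also for all subintervals of $I_*$, and $\|f\|_{I_*}\lesssim1$. Duhamel's formula for $f$ therefore gives $|\int_{I_*}\int_MfV\bar W|\lessapprox\mu^{\gamma_m-1}$. Finally, $[0,T]$ is the union of $O(L\mu)$ such intervals.
\end{proof}

\section{Energy Estimates}\label{sec:energy}
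We prove one estimate that applies both to solutions and to their differences, and then deduce Theorem~\ref{main}. Fix $s_0>s_m$.

\begin{proposition}\label{energy}
Let $T\le1$. Let $u,\tilde u$ be solutions of \eqref{pde} with norms at most $R$ in $L^\infty(0,T;H^{s_0})$, and put $v=u-\tilde u$. Let $\beta_\lambda>0$, and assume one of the following:
\begin{itemize}
\item[(a)] $\tilde u=0$, and $c_0\le\beta_{2\lambda}/\beta_\lambda\le1/4$ for all $\lambda$, where $c_0>0$;
\item[(b)] $\beta_\lambda=1$ for all $\lambda$.
\end{itemize}
Put $\alpha=\sup_\lambda\beta_\lambda^{-1}\|P_\lambda v\|_{L^\infty L^2}$ and $\alpha_0=\sup_\lambda\beta_\lambda^{-1}\|P_\lambda v(0)\|$. If $\alpha<\infty$, then $\alpha\le C\alpha_0$, where $C$ depends only on $M,N,s_0,R$ and $c_0$.
\end{proposition}

Choose $\gamma\in(\gamma_m,s_0-2)$ and $\eta\in(0,1)$ with $(1-\eta)(s_0-\gamma)\ge2$. Since $m/2<\gamma+1$,
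\begin{equation}\label{eta}
(1-\eta)(s_0-m/2)\ge(1-\eta)(s_0-\gamma-1)\ge1 .
\end{equation}
Smooth functions on $N$ are extended to the ambient space with compact support. For such a function $K$, possibly matrix-valued, and a given $\lambda$, put
\[
\delta K=K(u)-K(\tilde u),\qquad K^\flat=\sum_{\mu\le\lambda^{1-\eta}}P_\mu K(u),\qquad a=A^\flat .
\]
The matrix $a$ is real and skew-symmetric. The functions $K(u)$ and $\p_tK(u)$ are bounded in $H^{s_0}$ and $H^{s_0-2}$ respectively. So Bernstein's inequality and \eqref{eta} give
\begin{equation}\label{flat}
|K(u)-K^\flat|\lesssim\lambda^{-1},\quad|\p_tK^\flat|\lesssim\lambda,\quad|\nabla^{j+1}K^\flat|\lesssim\lambda^{(1-\eta)j}\quad(j\ge0).
\end{equation}
We decompose
\[
K(u)\Delta u-K(\tilde u)\Delta\tilde u=K^\flat\Delta v+R_K,\qquad R_K=(K(u)-K^\flat)\Delta v+\delta K\,\Delta\tilde u .
\]
The symbol $\OO(\lambda^j)$ denotes a function whose $L^\infty L^2$ norm is $\lesssim\lambda^j\alpha\beta_\lambda$. For functions of time, $X\equiv Y$ means that $|\int_0^t(X-Y)|\lesssim T^\theta(\alpha\beta_\lambda)^2$ for all $t\le T$.

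\begin{lemma}\label{waves}
For every smooth $F$ and every cutoff $\psi$,
\begin{gather}
\p_t\psi_\lambda v=a\Delta\psi_\lambda v+\OO(\lambda),\qquad\Pi^\flat\psi_\lambda v=\psi_\lambda v+\OO(\lambda^{-1}),\label{w1}\\
\|\psi_\lambda\delta F\|_{X_\lambda}\lesssim\alpha\beta_\lambda,\qquad\|\psi_\lambda F(u)\|_{X_\lambda}\lesssim\lambda^{-s_0},\label{w2}\\
\la R_A,\psi_\lambda v\ra\equiv0 .\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
Let $Q(u)(\nabla u,\nabla u)$ be a linear combination of the products $\nabla u^i\cdot\nabla u^j$, with coefficients smooth in $u$. Let $\delta Q$ be the difference of its values at $u$ and $\tilde u$. We first note that
\begin{equation}\label{moser}
\psi_\lambda\delta F=\OO(1),\qquad\psi_\lambda\delta Q=\OO(\lambda).
\end{equation}
In case (a) this follows from the Moser estimate
\[
\|P_\lambda\Phi(w)\|\lesssim\sum_\nu\min\{1,\nu/\lambda\}^k\|P_\nu w\|\qquad(\Phi(0)=0,\ w\text{ bounded}).
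\]
We apply it to $w=u$, and to $w=(u,X_1u,X_2u,\dots)$ for finitely many vector fields $X_i$ with $g^{-1}=\sum X_i\otimes X_i$. In case (b), $\delta F$ is linear in $v$ and $\delta Q$ is linear in $(v,\nabla v)$, with coefficients bounded in $H^{s_0-1}$. Such coefficients are multipliers of $B^0_{2,\infty}$ and $B^{-1}_{2,\infty}$, because $s_0-1>\max\{1,m/2\}$.

Next expand both factors of each product in $R_K$ dyadically. Consider a term whose two factors have frequencies $\mu\le\nu$, in either order. By \eqref{moser} and the $H^{s_0}$ bounds, the product of their $L^\infty L^2$ norms is $\lesssim\alpha c_{\mu\nu}$, where
\[
c_{\mu\nu}=\beta_\nu\big(\mu^{2-s_0}+\nu^2\mu^{-s_0}\mathbf 1_{\mu>\lambda^{1-\eta}}\big).
\]
The second summand is needed only when $K(u)-K^\flat$ carries the lower frequency. Put $\lambda_*=\max\{\lambda,\mu\}$. Summing first in $\nu$, we find
\begin{multline}\label{sum}
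\sum_{\mu\le\nu}\mu^\gamma\min\Big\{\frac\nu{\lambda_*},\frac{\lambda_*}\nu\Big\}^kc_{\mu\nu}\\
\lesssim\beta_\lambda\Big(\sum_\mu\mu^{\gamma+2-s_0}+\lambda^2\sum_{\mu>\lambda^{1-\eta}}\mu^{\gamma-s_0}\Big)\lesssim\beta_\lambda .
\end{multline}
Since $\min\{\lambda,\mu\}^{m/2}\le\lambda\mu^\gamma$, duality, Bernstein's inequality, (F3) and \eqref{sum} give $\psi_\lambda R_K=\OO(\lambda)$. By (F1), (F2) and \eqref{flat} it follows that
\begin{equation}\label{para}
\psi_\lambda\big(K(u)\Delta u-K(\tilde u)\Delta\tilde u\big)=K^\flat\Delta\psi_\lambda v+\OO(\lambda).
\end{equation}

The normal part of $\Delta u$ is quadratic in $\nabla u$. So, for a suitable $Q$,
\[
\p_tF(u)=(F'A)(u)\Delta u,\qquad\Delta F(u)=(F'\Pi)(u)\Delta u+Q(u)(\nabla u,\nabla u).
\]
By \eqref{moser} and \eqref{para}, the function $w=\psi_\lambda\delta F$ satisfies
\[
\p_tw=(F'A)^\flat\Delta\psi_\lambda v+\OO(\lambda),\qquad\Delta w=(F'\Pi)^\flat\Delta\psi_\lambda v+\OO(\lambda).
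\]
Taking $F(p)=p$ gives \eqref{w1}. For its second formula, which is trivial when $\lambda=1$, we use $\psi(x)/x$ in place of $\psi$.

For general $F$ put $w'=(F'A)^\flat\psi_\lambda v$. By \eqref{flat}, \eqref{w1} and $A^2=-\Pi$,
\[
\p_tw=\Delta w'+\OO(\lambda),\qquad\p_tw'=-\Delta w+\OO(\lambda).
\]
The decomposition $w^\pm=(w\mp iw')/2$ proves the first bound in \eqref{w2}. The second is its special case $\tilde u=0$, $\beta_\lambda=\lambda^{-s_0}$. Thus the bounds $\alpha c_{\mu\nu}$ hold also for the $X$ norms, and Proposition~\ref{tri} with \eqref{sum} gives \eqref{w3}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{energy}]
Let $\lambda$ be large.

\emph{Step 1: error terms.} Let $L_j$ denote any fixed differential operator of order at most $j$. Let each of $w_1,w_2$ be a component of some $K^\flat\lambda^{-i}L_i\psi_\lambda v$, where $K$ may be constant. By (F2), \eqref{flat} and \eqref{w2}, they have frequency $\lambda$ up to harmless errors, and their $X_\lambda$ norms are $\lesssim\alpha\beta_\lambda$. We claim that, entry by entry,
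\begin{align}
\lambda^{2-j}\int_M(L_ja)w_1w_2&\equiv0\qquad(j\ge2),\label{e1}\\
\lambda^{-j}\int_M(L_j\p_ta)w_1w_2&\equiv0\qquad(j\ge0),\label{e2}\\
\lambda\int_M\big(L_1(A(u)-a)\big)w_1w_2&\equiv0 .\label{e3}
\end{align}
Indeed, by (F2) and \eqref{w2}, $L_jP_\mu A(u)$ is a function of frequency $\mu$ with $X_\mu$ norm $O(\mu^{j-s_0})$, plus an error $O(\mu^{-k})$ in $L^\infty$. Apply Proposition~\ref{tri} to each piece. For \eqref{e1} we obtain the sum $\sum_{\mu\le\lambda}\lambda^{2-j}\mu^{j+\gamma-s_0}\lesssim1$. For \eqref{e3} we obtain $\lambda\sum_{\mu>\lambda^{1-\eta}}\mu^{1+\gamma-s_0}$, which is bounded by \eqref{eta}. Also by \eqref{w2}, $\p_tP_\mu A(u)$ is the sum of a term with $X_\mu$ norm $O(\mu^{2-s_0})$ and a term with $L^\infty L^2$ norm $O(\mu^{1-s_0})$, both of frequency $\mu$. The first is treated as before. The second is $O(\mu^{m/2+1-s_0})$ in $L^\infty$, which is summable. This proves \eqref{e2}.

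Write $\operatorname{ad}=[\HH,\cdot]$. The operator $\operatorname{ad}^na$ is a sum of terms $(L_ja)L_i$ with $i+j=2n$ and $j\ge n$. Hence, for any cutoffs $\psi,\tilde\psi$, \eqref{e1} gives
\begin{equation}\label{e4}
\lambda^{2-2n}\la(\operatorname{ad}^na)\psi_\lambda v,\tilde\psi_\lambda v\ra\equiv0\qquad(n\ge2).
\end{equation}
On functions of frequency $\lambda$, the operator $\lambda^{-2n}\operatorname{ad}^na$ has norm $O(\lambda^{-\eta n})$, and the symmetric operator
\[
b=[\HH,a]=-2\nabla a\cdot\nabla-\Delta a
\]
has norm $O(\lambda)$.

\emph{Step 2: the loss of a derivative.} Write $P_\lambda^2=p_\lambda$, and put $V=\chi_\lambda v$ with $\chi=1$ near the support of $p$. By \eqref{w3}, (F2) and the skew-symmetry of $a$,
\[
\frac d{dt}\|P_\lambda v\|^2\equiv-2\la a\HH V,p_\lambda V\ra=-\la(p_\lambda a\HH-\HH ap_\lambda)V,V\ra .
\]
Fourier inversion for $p$ and Taylor's formula give, between functions of frequency $\lambda$,
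\[
p_\lambda a=\sum_{n<k}\frac{\lambda^{-2n}}{n!}(\operatorname{ad}^na)(p^{(n)})_\lambda+O(\lambda^{-\eta k}).
\]
Put $q(x)=xp'(x)-p(x)$ and $W=q_\lambda v$. By \eqref{e4},
\begin{equation}\label{loss}
\frac d{dt}\|P_\lambda v\|^2\equiv-\la bW,V\ra .
\end{equation}

\emph{Step 3: the correction.} Put $Z=\HH^{-1}W$ and $\mathcal C=\la bZ,aV\ra$. Then $|\mathcal C|\lesssim\lambda^{-1}(\alpha\beta_\lambda)^2$. In $\mathcal C'$, the term containing $\p_tb$ is $\equiv0$ by \eqref{e2}, and $\la bZ,(\p_ta)V\ra\equiv0$ by \eqref{flat}. By \eqref{w1} and \eqref{flat},
\[
\p_tZ=-aW+\OO(\lambda^{-1}),\qquad a\p_tV=\HH V+\OO(\lambda).
\]
Using \eqref{e4} with $n=2$, we obtain
\begin{equation}\label{corr}
\mathcal C'\equiv\la abaW,V\ra+\la bZ,\HH V\ra\equiv\la abaW,V\ra+\la bW,V\ra .
\end{equation}
Differentiate $A^2=-\Pi$ along $u$, and multiply by $A$ on the left and $\Pi$ on the right. Since $\Pi(\nabla\Pi)\Pi=0$, this gives $A(\nabla A)A=\Pi(\nabla A)\Pi$. Consequently
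\begin{align*}
\la abaW,V\ra&\equiv-2\la a(\nabla A(u))a\cdot\nabla W,V\ra\\
&\equiv-2\la\Pi^\flat(\nabla A(u))\Pi^\flat\cdot\nabla W,V\ra\\
&\equiv-2\la\nabla A(u)\cdot\nabla W,V\ra\equiv\la bW,V\ra .
\end{align*}
The first and last steps use \eqref{e1}, \eqref{e3} and $|\nabla a|\lesssim1$. The second uses \eqref{flat}, and the third uses \eqref{w1}.

By \eqref{loss} and \eqref{corr}, $\frac d{dt}(\|P_\lambda v\|^2+\mathcal C/2)\equiv0$. Hence
\[
\beta_\lambda^{-2}\|P_\lambda v\|_{L^\infty L^2}^2\le\alpha_0^2+C(\lambda^{-1}+T^\theta)\alpha^2 .
\]
We use this for $\lambda>\lambda_0$. For $\lambda\le\lambda_0$, \eqref{w1} gives $\beta_\lambda^{-1}\|P_\lambda v\|_{L^\infty L^2}\le\alpha_0+CT\lambda_0^2\alpha$. Choosing $\lambda_0$ large and then $T$ small, we get $\alpha\le2\alpha_0$. A bounded number of iterations covers every $T\le1$.
\end{proof}

We now prove Theorem~\ref{main}. Replacing $J$ by $-J$ reverses time, so we consider only $t\ge0$.

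\begin{proof}[Existence]
Fix $s_0\in(s_m,s)$. First let $u_0$ be smooth with $\|u_0\|_{H^s}\le R+1$. Chihara's theorem, recalled in the introduction, gives a smooth solution that continues as long as its Sobolev norms stay bounded. While $t\le1$ and $\|u\|_{H^{s_0}}\le R+2$, Proposition~\ref{energy}(a) with $\beta_\lambda=\lambda^{-s}$ gives $\|P_\lambda u\|\le C\lambda^{-s}$, and the equation gives $\|\p_tu\|\le C$. Interpolation yields
\[
\|u(t)-u_0\|_{H^{s_0}}\le Ct^{1-s_0/s}.
\]
By continuity, the bound $R+2$ persists up to a time $T$ that does not depend on $u_0$.

For $\sigma\ge s$ put
\[
c_\lambda(u_0)=\sum_\nu\min\{\nu/\lambda,\lambda/\nu\}^{s-2}\,\nu^\sigma\|P_\nu u_0\| .
\]
The map $u_0\mapsto(c_\lambda)$ is Lipschitz from $H^\sigma$ to $\ell^2$. Unless $u_0=0$, the sequence $\beta_\lambda=\lambda^{-\sigma}c_\lambda$ satisfies (a). Hence
\begin{equation}\label{env}
\lambda^\sigma\|P_\lambda u\|_{L^\infty L^2}\le C_\sigma c_\lambda(u_0).
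\end{equation}
In particular all Sobolev norms stay bounded, and the smooth solution exists on $[0,T]$.

Now let $u_0\in H^\sigma(M;N)$ with $\|u_0\|_{H^s}\le R$. Mollifying and projecting onto $N$, we approximate it in $H^\sigma$ by smooth maps. By \eqref{env}, the corresponding solutions have uniformly small high-frequency tails in $C([0,T];H^\sigma)$. They are uniformly Lipschitz in time with values in $L^2$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];H^\sigma)$. The limit is $N$-valued, solves \eqref{pde}--\eqref{data}, and satisfies \eqref{env}.
\end{proof}

\begin{proof}[Uniqueness]
For two solutions in $L^\infty H^{s_0}$ with the same data, Proposition~\ref{energy}(b) applies with $\alpha_0=0$. So they coincide. Together with the existence proof for $\sigma>s$, this also gives the last assertion of Theorem~\ref{main}.
\end{proof}

\begin{proof}[Continuous dependence]
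If the data converge in $H^s$, then by \eqref{env} the solutions form a precompact set in $C([0,T];H^s)$, as above. By uniqueness, the only limit point is the solution with the limiting data.
\end{proof}

\section{Norm Inflation}\label{sec:ill}
We prove Theorem~\ref{ill}. Give $\mathbb C^3$ the group law
\[
a\cdot z=(a_1+z_1+a_2z_3-a_3z_2,\ a_2+z_2,\ a_3+z_3).
\]
The Iwasawa manifold is the compact complex manifold $N=\mathbb Z[i]^3\backslash\mathbb C^3$. We use the left-invariant Hermitian metric
\begin{equation}\label{iwasawa}
h=|dz_1+z_3dz_2-z_2dz_3|^2+|dz_2|^2+|dz_3|^2 .
\end{equation}
For $z:M\to\mathbb C^3$ put $\vartheta=\nabla z_1+z_3\nabla z_2-z_2\nabla z_3$. A variation $\dot z$ changes $\vartheta$ by
\[
\nabla(\dot z_1+z_3\dot z_2-z_2\dot z_3)+2\dot z_3\nabla z_2-2\dot z_2\nabla z_3 .
\]
The tension field is minus the gradient of the Dirichlet energy. So its components in the unitary coframe of \eqref{iwasawa} are
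\[
\operatorname{div}\vartheta,\qquad\Delta z_2+2\vartheta\cdot\nabla\bar z_3,\qquad\Delta z_3-2\vartheta\cdot\nabla\bar z_2,
\]
where the dot is complex bilinear. With $\mathcal L=\p_t-i\Delta$, equation \eqref{pde} becomes
\begin{equation}\label{sys}
\mathcal Lz_2=2i\vartheta\cdot\nabla\bar z_3,\quad\mathcal Lz_3=-2i\vartheta\cdot\nabla\bar z_2,\quad\mathcal Lz_1=z_2\mathcal Lz_3-z_3\mathcal Lz_2 .
\end{equation}
Let $p\in N$ be the class of $z=0$. Our solutions will be uniformly small, so $\|u-p\|_{H^s}\approx\|z\|_{H^s}$ by the Moser estimate.

\begin{proof}[The case $m\ge3$]
\emph{Step 1: a resonant triple.} Write points of $\mathbb S^m$ as $(\zeta,x')\in\mathbb C\times\mathbb R^{m-1}$, with $\zeta=x_0+ix_1$ and $x'=(x_2,\dots,x_m)$. Spherical harmonics of degree $k$ have eigenvalue $E_k=k(k+m-1)$. Let $\mu=2j+1$ be a large odd integer, and let $l=(E_\mu-m)/2$. This is an integer, $l\sim2j^2$, and
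\begin{equation}\label{res}
E_{l+1}=E_l+E_\mu .
\end{equation}
Put $\omega=(m-3)/2\ge0$ and
\[
\phi_1=\zeta^{l+1},\qquad\phi_2=\zeta^l,\qquad\phi_3=\zeta\,\frac{P_j^{(\omega,1)}(2|\zeta|^2-1)}{P_j^{(\omega,1)}(1)},
\]
where $P_j^{(\omega,1)}$ is the Jacobi polynomial. The measure on the sphere projects to a multiple of $(1-|\zeta|^2)^\omega$ times area on the unit disc. The three functions are spherical harmonics of degrees $l+1$, $l$ and $\mu$. The beta integral and the standard norms and bounds for Jacobi polynomials \cite[(4.3.3) and Theorem~7.32.2]{Szego} give
\[
\|\phi_1\|\approx\|\phi_2\|\approx\mu^{-(m-1)/2},\qquad\|\phi_3\|\approx\mu^{1-m/2},\qquad\|\phi_3\|_{L^\infty}\lesssim1 .
\]
Rodrigues' formula and $j$ integrations by parts give
\begin{equation}\label{coupling}
\frac1{\|\phi_1\|^2}\int_M\phi_1\bar\phi_2\bar\phi_3=\prod_{i=0}^{j-1}\frac{l-i}{l+\omega+3+i}\longrightarrow e^{-1/2}\qquad(\mu\to\infty).
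\end{equation}

\emph{Step 2: analytic norms.} Say that $f$ has \emph{type} $k$ if $f(e^{ia}\zeta,Ox')=e^{ika}f(\zeta,x')$ for all $a\in\mathbb R$ and $O\in O(m-1)$. The system \eqref{sys} is compatible with the types $l+1,l,1$ for $z_1,z_2,z_3$. Let $Df$ be the vector with entries
\[
\mu^{-1}(x_a\p_b-x_b\p_a)f,\qquad a\le1<b .
\]
The operator $D$ commutes with $\Delta$. If $f,f'$ have types $k,k'$, then
\begin{equation}\label{grad}
\nabla f\cdot\nabla\bar f'=kk'f\bar f'+\mu^2Df\cdot D\bar f' .
\end{equation}

If $f$ has a type, then $F=|D^nf|$ is invariant under $SO(2)\times O(m-1)$, and $|\nabla F|\le\mu|D^{n+1}f|$. Since $m\ge3$, every orbit contains a circle of radius at least $1/2$. So every ball of radius $1/\mu$ has $\gtrsim\mu$ disjoint images under this group. Applying the Sobolev inequality on such balls and summing, we get
\[
\|F\|_{L^q}\lesssim\mu^{(m-1)(1/r-1/q)}\big(\|F\|_{L^r}+\mu^{-1}\|\nabla F\|_{L^r}\big),\qquad\frac1r-\frac1q=\frac1{2m}.
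\]
After $m$ iterations,
\begin{equation}\label{sob}
\|D^nf\|_{L^\infty}\lesssim\mu^{(m-1)/2}\sum_{i\le m}\|D^{n+i}f\| .
\end{equation}
For $0<\rho\le1$ define
\[
\|f\|_\rho=\mu^{(m-1)/2}\sum_{n\ge0}\frac{\rho^n}{n!}\sum_{i\le2m+2}\|D^{n+i}f\| .
\]
The group $e^{it\Delta}$ is isometric and strongly continuous for these norms. Functions of finite norm are smooth, because the entries of $D$ generate the Lie algebra of rotations. Leibniz's rule and \eqref{sob} give, for functions having types and uniformly in $\mu$,
\begin{equation}\label{alg}
\begin{gathered}
\|ff'\|_\rho\lesssim\|f\|_\rho\|f'\|_\rho,\qquad\|Df\|_{\rho'}\le\frac{\|f\|_\rho}{\rho-\rho'}\quad(\rho'<\rho),\\
\|Df\cdot Df'\|_\rho\lesssim\|Df\|_\rho\|f'\|_\rho+\|f\|_\rho\|Df'\|_\rho .
\end{gathered}
\end{equation}

Bernstein's inequality for trigonometric polynomials gives $|D^n\phi_3|\le C^{n+1}$. So $\phi_3$, $D\phi_3$ and their conjugates are uniformly bounded multipliers for these norms. The entries of $D^n\phi_1$ are spherical harmonics of degree $k=l+1$ whose frequencies in $\arg\zeta$ are at least $k-n$. Hence
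\[
\|D^{n+1}\phi_1\|^2\le\mu^{-2}\big(E_k-(k-n)_+^2\big)\|D^n\phi_1\|^2\le C(n+1)\|D^n\phi_1\|^2,
\]
and so $\|\phi_1\|_\rho\lesssim1$.

\emph{Step 3: the solution.} Put $\Lambda=\log\mu$ and
\[
\ep_1=\frac1{\Lambda\mu^{2s}\|\phi_1\|},\quad\ep_2=\Lambda^2\ep_1,\quad\ep_3=\frac1{\Lambda\mu^s\|\phi_3\|},\quad t_*=\frac{\Lambda^2}{\mu^2\ep_3}.
\]
The $\ep_i$ tend to zero, and so does $t_*\approx\Lambda^3\mu^{s-m/2-1}$. We look for $z_i=\ep_iZ_i$, where
\[
Z_1=e^{it\Delta}(\phi_1+w_1),\qquad Z_2=e^{it\Delta}w_2,\qquad Z_3=e^{it\Delta}(\phi_3+w_3),
\]
and $w(0)=0$. In the time variable $t'=t/t_*$, the system \eqref{sys} takes the form $\p_{t'}w=\mathcal F(t',w)$.

By \eqref{grad}, $\nabla Z_i\cdot\nabla\bar Z_{i'}$ is a combination of $Z_i\bar Z_{i'}$ and $DZ_i\cdot D\bar Z_{i'}$. The coefficients are $O(\mu^2)$ if $i$ or $i'$ is $3$, and $O(\mu^4)$ otherwise. Thus each $e^{it\Delta}\mathcal F_i$ is a polynomial in $Z$, $DZ$ and their conjugates. Every monomial has at most two differentiated factors and at least one factor with index $1$ or $2$. The polynomial $e^{it\Delta}\mathcal F_2$ contains the term
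\begin{equation}\label{lead}
2i\mu^{-2}\nabla Z_1\cdot\nabla\bar Z_3,
\end{equation}
whose coefficients are bounded. All other coefficients in the three polynomials are $O(\varrho)$, where
\begin{equation}\label{small}
\varrho=\Lambda^2\ep_3+\Lambda^2\mu^2(\ep_2/\ep_3)^2 .
\end{equation}
The last term is $\approx\Lambda^6\mu^{3-2s}$. Since $s>m/2\ge3/2$, we have $\varrho\to0$.

By Step 2, uniformly in $\mu$ and $t'$, we have $\|\mathcal F(t',0)\|_\rho\le C/(1-\rho)$ and
\[
\|\mathcal F(t',w)-\mathcal F(t',\tilde w)\|_{\rho'}\le\frac{C\|w-\tilde w\|_\rho}{\rho-\rho'}\qquad(\|w\|_\rho,\|\tilde w\|_\rho<1),
\]
and $\mathcal F$ is continuous in $t'$. These are the hypotheses of Nishida's abstract Cauchy--Kowalevski theorem \cite{Nishida}. It gives $c>0$, independent of $\mu$, and a solution with $\|w\|_{1/2}<1$ for $0\le t'\le c$. The map $z$ is smooth, and tends to zero uniformly by \eqref{sob}. By \eqref{alg} and the equations for $w_1$ and $w_3$, we have $\|w_1\|_{1/4}+\|w_3\|_{1/4}\lesssim\varrho$.

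Integration by parts and \eqref{res} give
\[
\la\nabla\phi_1\cdot\nabla\bar\phi_3,\phi_2\ra=\tfrac12(E_{l+1}+E_\mu-E_l)\int_M\phi_1\bar\phi_2\bar\phi_3=E_\mu\int_M\phi_1\bar\phi_2\bar\phi_3 .
\]
When \eqref{lead} is paired with $e^{it\Delta}\phi_2$, the time oscillations cancel, again by \eqref{res}. Therefore
\[
\p_{t'}\la w_2,\phi_2\ra=2i\frac{E_\mu}{\mu^2}\int_M\phi_1\bar\phi_2\bar\phi_3+O(\varrho)\|\phi_2\|^2 .
\]
By \eqref{coupling}, $|\la w_2,\phi_2\ra|\gtrsim\|\phi_2\|^2$ at $t'=c$. We conclude that
\[
\|z(0)\|_{H^s}\approx\Lambda^{-1},\qquad\|z_2(ct_*)\|_{H^s}\gtrsim\ep_2\mu^{2s}\|\phi_2\|\approx\Lambda .
\]
Letting $\mu\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[The case $m=2$]
On the torus, with coordinates $(x,y)$, take $\phi_2=e^{i\mu^2x}$, $\phi_3=e^{i\mu y}$ and $\phi_1=\phi_2\phi_3$. The eigenvalue of $\phi_1$ is the sum of the other two, and $\nabla\phi_1\cdot\nabla\bar\phi_3=\mu^2\phi_2$. Define $\ep_i$, $t_*$ and $Z_i$ as in Step 3, with $w_i\in\mathbb C\phi_i$. Then \eqref{sys} reduces to a polynomial system of ordinary differential equations on $\mathbb C^3$. Apart from \eqref{lead}, its coefficients are $O(\varrho)$, with $\varrho$ as in \eqref{small}. Since $1<s<2$,
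\[
t_*\approx\Lambda^3\mu^{s-2}\to0,\qquad\varrho\approx\Lambda\mu^{-s}+\Lambda^6\mu^{2-2s}\to0 .
\]
So on a fixed interval $0\le t'\le c$ we have $w_1,w_3=O(\varrho)$ and $w_2=(2it'+O(\varrho))\phi_2$. As before, $\|z(0)\|_{H^s}\approx\Lambda^{-1}$ and $\|z_2(ct_*)\|_{H^s}\approx\Lambda$.
\end{proof}

\end{document}
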